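\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,booktabs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\e}{\varepsilon}
\newcommand{\h}{\mathfrak h}
\newcommand{\inc}{\operatorname{inc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bKT}{\beta_{\mathrm{KT}}}

\begin{document}

\title{Binding of disclinations and two-step melting in a planar lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
According to the theory of Kosterlitz, Thouless, Halperin, Nelson and Young, a planar crystal melts in two steps: first dislocations unbind, and then disclinations. We study this scenario on the triangular lattice with harmonic nearest-neighbor bonds and integer slip. The model is geometrically linear, and disclinations may appear in any number and arrangement.

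Our main result is that at low temperature the lattice has long-range orientational order and algebraic translational order. For large core energy this holds throughout the predicted range $\beta Yb^2>16\pi$. After adding a rotational stiffness, we prove that one and the same energy has a solid, a hexatic and a liquid phase. The main tool is a decomposition of the Gibbs measure which groups the disclinations into sparse clusters with zero Frank angle and zero Burgers vector.
\end{abstract}

\section{Introduction}

This paper concerns planar lattices in which many wedge disclinations are present at once. A disclination is an angular defect, such as an atom with five or seven neighbors in a triangular lattice. Two opposite disclinations form a dislocation, and a row of dislocations forms a grain boundary. We ask whether the lattice keeps a common orientation when thermal fluctuations are free to create all these defects.

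The expected answer dates from the 1970s \cite{KT73,NH79,Y79} and is known as KTHNY theory. It predicts three phases, which differ in the decay of two correlation functions.
\begin{center}
\begin{tabular}{lll}\toprule
phase & translational correlation & orientational correlation\\ \midrule
solid & power law & no decay\\
hexatic & exponential & power law\\
liquid & exponential & exponential\\ \bottomrule
\end{tabular}
\end{center}
When defect cores are expensive, it also predicts that the solid is stable for
\begin{equation}\label{KTcrit}
\beta Yb^2>16\pi ,
\end{equation}
where $\beta$ is the inverse temperature, $Y$ is Young's modulus and $b$ is the length of the shortest Burgers vector. The three phases have been seen in colloidal monolayers \cite{ZLM99}. Lattice models for them were proposed by Nelson \cite{N82} and Kleinert \cite{K88}, and simulations show two transitions when the rotational stiffness is large \cite{JK88}.

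Our starting point is the work of Cesana and van Meurs \cite{CvM}. They derive the continuum limit of a nearest-neighbor energy on the triangular lattice, with one disclination imposed by a boundary condition. Their stated goal is a lattice theory that covers systems of disclinations together with dislocations and grain boundaries, and that predicts the effect of these defects on the material at large. At zero temperature there has been much progress since; see \cite{CDM24,BCM26} for systems of disclinations, \cite{KZ26} for polycrystals and \cite{KMP26} for thin sheets.

Much less is known at positive temperature. Mermin \cite{M68} ruled out long-range translational order in the plane, and observed that a harmonic crystal without defects keeps its orientation. Orientational order is proved in \cite{MR09,HMR14,A15} for planar models in which defects are excluded or restricted a priori. With unrestricted dislocations, order is known in three dimensions: see \cite{BCHMR19} for a mesoscopic model, and Giuliani and Theil \cite{GT22} for the lattice model of Ariza and Ortiz \cite{AO05}. Both models are geometrically linear, and both proofs use that a dislocation loop pays for its length. In the plane a pair of dislocations pays only the logarithm of its size, which is also the order of its entropy. To our knowledge, neither the solid nor the hexatic phase has been established in a planar elastic model with unrestricted defects.

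We establish both. We take the bond energy of \cite{CvM} in its harmonic approximation and allow every bond to slip, as in \cite{AO05}. Our main result, Theorem \ref{t:main}, bounds the correlations of this model from below by those of the defect-free crystal, with an arbitrarily small loss in the exponent. It holds at low temperature for every core energy, and at each temperature in the range \eqref{KTcrit} if the core energy is large enough. Theorem \ref{t:phases} then gives all six entries of the table for a single energy. We do not treat finite rotations, and we do not prove that the solid melts as soon as \eqref{KTcrit} fails.

The closest mathematical work is that of Fr\"ohlich and Spencer \cite{FS81} on the scalar Coulomb gas, which Marchetti and Klein \cite{MK91} extended up to the scalar analogue of \eqref{KTcrit}. Those theorems do not apply here, because the elastic energy does not control the local rotation: a wall of dislocations turns the lattice without creating long-range strain. We borrow from them the multiscale grouping of charges into neutral clusters, and the use of test functions that are flat on smaller clusters. We replace their trigonometric expansions and complex translations by a repeated splitting of Fortuin--Kasteleyn type \cite{FK72}, which needs only positive definiteness (Lemma \ref{l:split}). The rotation is then controlled by a stress field that avoids all clusters (Lemma \ref{l:divert}). The bounds for the other two phases use more standard arguments.

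Section \ref{s:model} sets up the model. Section \ref{s:main} states the two theorems and proves Theorem \ref{t:main} from five lemmas, which occupy Section \ref{s:tech}. In Section \ref{s:phys} we prove Theorem \ref{t:phases} and treat other bond energies. Section \ref{s:future} lists open problems. Two computations are left to the Appendix.

\section{The lattice energy $H$}\label{s:model}

We begin with the geometry. Let $e_1=(1,0)$, and let $e_2,e_3$ be its rotations by $2\pi/3$ and $4\pi/3$. Set
\[
\cL=\Z e_1+\Z e_2,\qquad \cL^*=\{v\in\R^2: v\cdot e_j\in\Z \text{ for } j=1,2,3\}.
\]
If $x-y=m_1e_1+m_2e_2$, we put $d(x,y)=\max(|m_1|,|m_2|)$. The closed balls $B(x,r)\subset\cL$ of this distance are called \emph{rhombi}. We write $T_jh(x)=h(x+e_j)$ and $\partial_j=T_j-1$.

A \emph{bond field} $s$ assigns a real number $s_j(x)$ to each bond $[x,x+e_j]$. An example is $\nabla h=(\partial_jh)_j$. A bond lies in a set if both its endpoints do. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $\ell^2$ product and norm, and $\|s\|_F$ for the norm over the bonds in $F$. For a displacement $u:\cL\to\R^2$ and a bond field $s$ we define the strain, the rotation and the incompatibility by
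\[
(Du)_j=\partial_ju\cdot e_j,\qquad \omega(u)=\partial_1u\cdot e_2,\qquad
\inc s=\partial_2\partial_3s_1+\partial_3\partial_1s_2+\partial_1\partial_2s_3 .
\]
Thus $\inc s(x)$ is the sum of $s$ over the six bonds at $x$, minus its sum over the hexagon around $x$. Since $e_1+e_2+e_3=0$, we have $\inc D=0$. Moreover,
\begin{equation}\label{incnorm}
\|\inc s\|^2\le48\|s\|^2 .
\end{equation}

The quadratic bond energy of \cite{CvM}, at unit lattice spacing and without the volume term, is $\frac12\|Du\|^2$ to leading order in $u$. We let the rest length of each bond change by an integer. With $n$ the integer-valued bond field of these slips, the elastic strain and the \emph{disclination charge} are
\[
\e=Du-n,\qquad q=\inc\e=-\inc n .
\]
To first order, the slipped triangles around $x$ have angle sum $2\pi+\phi q(x)$, where $\phi=2/\sqrt3$. So $\phi$ is the linearized form of the Frank angle $\pi/3$. A single slip creates two positive and two negative disclinations, as a bond flip does. A cluster with $\sum q(x)=0$ is a dislocation, whose Burgers vector is $\phi\sum q(x)x^\perp\in\cL^*$ up to sign. Hence $b=2/\sqrt3$. For unit springs $Y=2/\sqrt3$, so \eqref{KTcrit} reads
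\[
\beta>\bKT:=6\sqrt3\,\pi .
\]

To model rotational stiffness we follow \cite{NH79,K88} and add an angle $\theta(x)$, which is tied elastically to $\omega(u)(x)$. Let $\Omega=B(0,N)$, and let $\cE$ be the set of bonds with at least one endpoint in $\Omega$. A \emph{state} is a triple $(\e,\tau,\nu)\in\R^\cE\times\R^\Omega\times\R^\cE$ such that
\begin{equation}\label{state}
\e\equiv Du,\qquad \tau\equiv\theta-\omega(u),\qquad \nu\equiv\nabla\theta\pmod 1
\end{equation}
for some $u$ and $\theta$ that vanish outside $\Omega$. We extend $\e$ by zero to all bonds. A state determines $u$ modulo $\cL^*$ and $\theta$ modulo $1$. The states form a closed subgroup $\Gamma$ of a Euclidean space. The energy is
\begin{equation}\label{H}
H=\frac12\|\e\|^2+w\|q\|^2+\frac12\|\tau\|^2+\frac\kappa2\|\nu\|^2 ,
\end{equation}
where $w\ge0$ is the core energy and $\kappa\ge0$ is the rotational stiffness. If $\kappa=0$, then $\theta$ decouples, and we omit $\theta,\tau,\nu$. The state space is then $\Gamma_0=\{Du-n\}\subset\R^\cE$.

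The Gibbs measure has density proportional to $e^{-\beta H}$ with respect to Haar measure. In other words, we integrate $u$ and $\theta$ over their tori and sum over all integers hidden in \eqref{state}. We denote its expectation by $\langle\cdot\rangle_N$.

\begin{rem}[Symmetry]
Away from the boundary, $H$ is invariant under translations of $u$ and under the linearized rotations
\begin{equation}\label{rot}
u(x)\mapsto u(x)+a\phi x^\perp,\qquad \theta\mapsto\theta+a,\qquad a\in\R/\Z .
\end{equation}
The rotation \eqref{rot} multiplies $\psi(x):=e^{2\pi i\omega(u)(x)}$ by $e^{2\pi ia}$, and $a=1$ corresponds to one Frank angle. So $\psi$ is the sixfold bond-orientational order parameter of the model.
\end{rem}

For finitely supported $f:\cL\to\cL$, the function $\xi_f=e^{2\pi i(f,u)}$ is a character of $\Gamma$ and has real expectation. We set $\langle\xi_f\rangle=\liminf_{N}\langle\xi_f\rangle_N$. All our bounds hold equally for the upper limit, and thus in every limiting state. For $G\in\cL\setminus\{0\}$, the translational and orientational correlations are
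\[
g_G(x,y)=\big\langle e^{2\pi iG\cdot(u(x)-u(y))}\big\rangle,\qquad g_6(x,y)=\big\langle\psi(x)\overline{\psi(y)}\big\rangle .
\]

\section{Solid, hexatic and liquid phases}\label{s:main}

In the infinite harmonic crystal without slip, $\xi_f$ has expectation $\exp(-2\pi^2\cV(f)/\beta)$, where
\begin{equation}\label{V}
\cV(f)=\sup\Big\{\frac{(f,v)^2}{\|Dv\|^2}: v\ne0\text{ finitely supported}\Big\}.
\end{equation}
This number is finite if $\sum f=0$ (Lemma \ref{l:V}). The first theorem shows that the defects hardly change this expectation.

\begin{thm}\label{t:main}
Let $\beta_1>\bKT$ and $\delta\in(0,1)$. There is $\gamma_0$ such that, if $\beta\ge\beta_1$ and $\beta w\ge\gamma_0$, then
\begin{equation}\label{main}
\langle\xi_f\rangle_N\ge(1-\delta)\exp\Big(-(1+\delta)\frac{2\pi^2}{\beta}\cV(f)\Big)
\end{equation}
for all $\kappa\ge0$, all $N$, and all $f:\cL\to\cL$ with $\sum f=0$ and $\#\supp f\le4$. Moreover, there is $\beta_0(\delta)$ such that the same holds for every $w\ge0$ if $\beta\ge\beta_0(\delta)$.
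\end{thm}

\begin{thm}\label{t:phases}
There are absolute constants $J_*,K_*>0$ for which the following holds. Here $r=|x-y|\ge1$, and $c,C>0$ do not depend on $x,y$.
\begin{itemize}
\item[\rm(S)] Under either hypothesis of Theorem \ref{t:main}, and with $\eta=16\pi|G|^2/(3\sqrt3\,\beta)$,
\[
\langle\psi(x)\rangle\ge c,\qquad g_6(x,y)\ge c,\qquad c\,r^{-(1+\delta)\eta}\le g_G(x,y)\le Cr^{-\eta}.
\]
\item[\rm(H)] If $\beta(1+96w)\le J_*$ and $\beta\kappa\ge K_*$, then
\[
\langle\psi(x)\rangle=0,\qquad c\,r^{-1}\le g_6(x,y)\le Cr^{-c},\qquad |g_G(x,y)|\le Ce^{-cr}.
\]
\item[\rm(L)] If $\beta(1+96w)\le J_*$ and $\beta\kappa\le J_*$, then $|g_6(x,y)|+|g_G(x,y)|\le Ce^{-cr}$.
\end{itemize}
In particular, if $\kappa>(1+96w)K_*/J_*$, then each of the three cases holds on an interval of temperatures.
\end{thm}

We prove Theorem \ref{t:main} in Section \ref{s:pf} and Theorem \ref{t:phases} in Section \ref{s:melt}.

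\subsection{Classical inequalities}

We call a function on a locally compact abelian group \emph{positive definite} if it is continuous and of positive type. Characters are positive definite, and so is $e^{-Q}$ for every quadratic form $Q\ge0$. The class is closed under products, under composition with homomorphisms, and under extension by zero from an open subgroup. We use repeatedly that
\begin{equation}\label{pd}
\text{an integrable positive definite function has nonnegative integral.}
\end{equation}

The next lemma is a form of Ginibre's inequality \cite{G70}; see \cite{RS17,AHPS}. We recall its short proof.

\begin{lem}[Monotonicity]\label{l:mono}
Let $\Gamma\subset\R^m$ be a closed subgroup and let $Q$ be a strictly positive quadratic form. The expectation of any character of $\Gamma$ under the weight $e^{-Q}$ is nondecreasing in $Q$.
\end{lem}

\begin{proof}
Every character has the form $\zeta\mapsto e^{ia\cdot\zeta}$. The map $(\zeta,\zeta')\mapsto(\zeta+\zeta',\zeta-\zeta')$ sends $\Gamma^2$ isomorphically onto the union of the sets $S\times S$ with $S\in\Gamma/2\Gamma$. Writing the covariance of $\cos(a\cdot\zeta)$ and $\cos(a'\cdot\zeta)$ with two independent copies, we see that it is a positive multiple of
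\[
\sum_S\Big(\int_S\sin\frac{a\cdot\zeta}2\,\sin\frac{a'\cdot\zeta}2\,e^{-Q(\zeta)/2}\,d\zeta\Big)^2 .
\]
Expanding at $a'=0$ shows that $\cos(a\cdot\zeta)$ and $(a'\cdot\zeta)^2$ have nonpositive covariance. Any increase of $Q$ is a sum of such squares.
\end{proof}

Summing a factor $e^{-Jt^2/2}$ of the Gibbs weight over its integer gives a multiple of
\begin{equation}\label{villain}
\vartheta_J(t)=\sum_{m\in\Z}e^{-2\pi^2m^2/J}e^{2\pi imt},
\end{equation}
which tends uniformly to $1$ as $J\to0$. Hence we can only lower $\langle\xi_f\rangle_N$ by deleting the bending terms from \eqref{H}. The same is true if we delete the core term and then any of the other terms.

For upper bounds we use the spin-wave estimate of \cite{MS77} in the following form. Suppose that along each orbit of a translation flow the weight is proportional to $e^{-\alpha(t-t_0)^2/2}$, with $t_0$ depending on the orbit. Suppose that the flow multiplies a character $\xi$ by $e^{2\pi imt}$. Integrating along the orbits first gives
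\begin{equation}\label{sw}
|\langle\xi\rangle|\le e^{-2\pi^2m^2/\alpha}.
\end{equation}

Finally, the lower bound in (H) uses the theorem of Fr\"ohlich and Spencer \cite{FS81} on the Villain model. Consider angles $\theta\in\R/\Z$ on a square in $\Z^2$, with zero boundary values and weight $\prod\vartheta_K(\nabla\theta)$. There is $K_*$ such that for $K\ge K_*$ and $x\neq y$, in the infinite-volume limit,
\begin{equation}\label{FS}
\big\langle e^{2\pi i(\theta(x)-\theta(y))}\big\rangle\ge c|x-y|^{-1}.
\end{equation}

\subsection{Proof of Theorem \ref{t:main}}\label{s:pf}

Fix $\sigma\in(0,\frac1{10})$ with
\begin{equation}\label{sigma}
\frac{\beta_1}{\bKT}>\frac{(1+\sigma)^2}{1-2\sigma}.
\end{equation}
For a large number $L_0$ we define
\[
\Lambda_k=L_k^{\sigma/10},\qquad L_{k+1}=\Lambda_kL_k,\qquad R_k=\Lambda_k^{1-\sigma}L_k,\qquad \lambda_k=(2+2\sigma)\log\Lambda_k .
\]
Thus $L_k\ll R_k\ll L_{k+1}$. Here and in Section \ref{s:tech}, constants depend only on $\sigma$. The symbol $o(1)$ refers to $L_0\to\infty$ and is uniform in all other data. As $\Lambda_k$ grows doubly exponentially,
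\begin{equation}\label{sum}
\sum_{k\ge0}C^{k+1}\Lambda_k^{-a}=o(1)\quad\text{for all fixed } C,a>0 .
\end{equation}

Let $A_k\subset\cL$ be finite. An \emph{island of level $k$} is a nonempty set $I\subset A_k$ of $d$-diameter at most $24L_k$ with $d(I,A_k\setminus I)>L_{k+1}$. Distinct islands of level $k$ are more than $L_{k+1}$ apart. We choose $x_I\in I$ by a fixed rule and set
\[
B_I=B(x_I,R_k),\qquad M_I(\e)=\sum_{x\in I}\inc\e(x)\,(1,\,x-x_I)\in\R^3 .
\]
On $\Gamma_0$, the map $M_I$ takes values in $\Z\times\cL$. It records the Frank angle and the Burgers vector of $I$. The rhombi $B(x_I,5R_k)$ of level $k$ are disjoint, and we denote their union by $U_k$.

A \emph{history} $\h$ of length $k$ is a sequence $A_0\supset\dots\supset A_k$ of finite sets, where $A_{j+1}$ arises from $A_j$ by deleting some of its islands of level $j$. The other islands \emph{survive}. Islands of different levels are regarded as different, even if they coincide as sets. We put
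\[
V_\h=\{\e\in\R^\cE:\ \inc\e=0\text{ outside }A_0,\ \ M_I(\e)=0\text{ for every deleted island }I\}.
\]
Let $F_I$ be the set of bonds in $B_I$ that have no endpoint in $A_0$ and lie in no $B_{I'}$ of lower level. The sets $F_I$ are pairwise disjoint.

The proof uses five facts, whose precise forms are in Section \ref{s:tech}.
\begin{itemize}
\item A Gaussian factor in an integer variable can be traded for the constraint that this variable vanishes, except with small probability (Lemma \ref{l:split}).
\item The charge of an island with $M_I=0$ is generated by slips inside $B_I$ (Lemma \ref{l:alg}).
\item A stress can be diverted around all the rhombi $B_I$ (Lemma \ref{l:divert}).
\item For a history $\h$ of length $k$ and an island $I$ of level $k$ (Lemma \ref{l:energy}),
\begin{equation}\label{energy}
\lambda_k|M_I(\e)|^2\le\frac{\beta_1}2\|\e\|_{F_I}^2\qquad\text{for all }\e\in V_\h .
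\end{equation}
\item Islands of high level are rare (Lemma \ref{l:sparse}).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:mono} we may take $\kappa=0$. With $\gamma=\beta w$, the weight on $\Gamma_0$ is
\[
W=e^{-\beta\|\e\|^2/2}\prod_xe^{-\gamma q(x)^2},
\]
where $x$ runs over the finitely many sites at which $q$ can be nonzero.

\textbf{Decomposition.} For each $k$ we write $W=\sum_\h W_\h$, a sum over histories of length $k$, with
\begin{equation}\label{Wh}
W_\h=P_\h\exp\Big(-\frac\beta2\|\e\|^2+\sum_{j<k}\ \sum_{I\text{ of level }j}\lambda_j|M_I|^2\Big).
\end{equation}
Here $P_\h\ge0$ is positive definite and vanishes outside $V_\h$. We give $\h$ the probability $\int W_\h/\int W$.

For $k=0$ we apply Lemma \ref{l:split} to the factors $e^{-\gamma q(x)^2}$, and let $A_0$ be the random set that it produces.

Given $W_\h$ of length $k$, write $W_\h=W'\prod_Ie^{-\lambda_k|M_I|^2}$, with the product over the islands of level $k$. Then $W'$ is given by \eqref{Wh} with $j\le k$ in place of $j<k$. The spaces $V_\h$ decrease along a history, so \eqref{energy} holds on $V_\h$ for all islands of level at most $k$. The sets $F_I$ are disjoint, and hence the exponent in $W'$ is a nonpositive quadratic form on $V_\h$. As $\Gamma_0\cap V_\h$ is an open subgroup of $\Gamma_0$, the function $W'$ is positive definite. We may therefore apply Lemma \ref{l:split} to the factors $e^{-\lambda_k|M_I|^2}$. We let the islands in the resulting random set survive, and delete the others. This gives \eqref{Wh} for $k+1$.

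By Lemma \ref{l:split}, any $m$ given sites all lie in $A_0$ with probability at most $(Ce^{-\gamma})^m$. Conditionally on $\h$, any $m$ given islands of level $k$ all survive with probability at most $(Ce^{-\lambda_k})^m$. So the hypotheses of Lemma \ref{l:sparse} hold once $\gamma\ge\gamma_0(L_0)$, and
\begin{equation}\label{Uk}
\PP(x\in U_k)\le C\Lambda_k^{-8}\qquad\text{for all }x,k.
\end{equation}

For large $k$ the set $A_k$ is empty or a single island. It therefore becomes empty almost surely, and we stop when it does. We have written the Gibbs measure as a mixture of the measures with weights $W_\h$, over such complete histories. In a complete history, the deleted islands partition $A_0$.

\textbf{A stress that avoids the defects.} By \eqref{V} and the Riesz representation theorem, there is a bond field $s$ with $D^*s=f$ and $\|s\|^2=\cV(f)$. With $C_1$ from Lemma \ref{l:divert}, set
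\[
Z=\sum_kC_1^{k+1}\|s\|_{U_k}.
\]
Call a complete history \emph{good} if no $U_k$ meets $\supp f$ and $Z\le\frac\delta3\|s\|$. By \eqref{Uk} and \eqref{sum}, the first condition fails with probability $o(1)$, and
\[
\EE Z\le C\sum_kC_1^{k+1}\Lambda_k^{-4}\|s\|=o(1)\|s\|.
\]
We fix $L_0$ so large that the history is good with probability at least $1-\delta$.

Let $\h$ be good. Lemma \ref{l:divert} gives a field $s'$ that vanishes in every $B_I$, with $D^*s'=f$ and $\|s'\|^2\le(1+\delta)\cV(f)$. We claim that
\begin{equation}\label{lift}
\xi_f=e^{2\pi i(s',\e)}\qquad\text{on }\Gamma_0\cap V_\h .
\end{equation}
Let $\e=Du-n\in V_\h$. For each deleted island, Lemma \ref{l:alg}(iii) gives an integer field $n_I$ supported in $B_I$ with $\inc n_I=q\mathbf 1_I$. Then $\inc(n+\sum n_I)=0$. By Lemma \ref{l:alg}(i), $n+\sum n_I=Dv$ for a finitely supported $v:\cL\to\cL^*$. Since $(s',n_I)=0$,
\[
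(f,u)=(s',Du)=(s',\e)+(s',Dv)=(s',\e)+(f,v).
\]
The last term is an integer, which proves \eqref{lift}.

\textbf{Lower bound.} Let $O$ be the set of bonds of $\cE$ that lie in no $B_I$. It is disjoint from every $F_I$. Hence, by \eqref{energy} as above, $W_\h=e^{-\beta\|\e\|_O^2/2}\widetilde P$ with $\widetilde P$ positive definite. The function
\[
\e\mapsto e^{-\beta\|\e\|_O^2/2}\Big(\cos2\pi(s',\e)-e^{-2\pi^2\|s'\|_O^2/\beta}\Big)
\]
is positive definite on $\R^O$. Indeed, its Fourier transform at $t$ is a positive multiple of $\cosh(4\pi^2(s',t)/\beta)-1$. We multiply it by $\widetilde P$ and use \eqref{pd} and \eqref{lift} to obtain
\[
\int\xi_fW_\h\ge e^{-2\pi^2\|s'\|^2/\beta}\int W_\h .
\]
For histories that are not good, \eqref{pd} still gives $\int\xi_fW_\h\ge0$. Summing over $\h$ proves \eqref{main}.

\textbf{Arbitrary core energy.} Take $\gamma_0$ for the data $\beta_1=2\bKT$ and $\delta/2$. By \eqref{incnorm},
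\[
\frac\beta2\|\e\|^2\ge\frac{\beta-96\gamma_0}2\|\e\|^2+\gamma_0\|q\|^2 .
\]
For large $\beta$, Lemma \ref{l:mono} and the first part give \eqref{main} with $\delta/2$ and $\beta-96\gamma_0$ in place of $\delta$ and $\beta$. This implies \eqref{main} as soon as $(1+\delta/2)\beta\le(1+\delta)(\beta-96\gamma_0)$.
\end{proof}

\section{Technical steps in the proof of Theorem \ref{t:main}}\label{s:tech}

We now prove the five lemmas. Throughout, $L_0$ is large.

\subsection{Splitting a Gaussian factor}

Let $\mathbb M$ be $\Z$ or $\Z\times\cL$. For $\lambda\ge1$ set $z=\sum_{M\in\mathbb M\setminus\{0\}}e^{-\lambda|M|^2}$. The shortest nonzero vectors of $\mathbb M$ have length $1$, so $z\le Ce^{-\lambda}$. We assume $z\le\frac12$ and write
\[
e^{-\lambda|M|^2}=\rho^0(M)+\rho^1(M),\qquad \rho^0=(1-z)\mathbf 1_{\{0\}} .
\]

\begin{lem}\label{l:split}
The functions $\rho^0,\rho^1$ are nonnegative and positive definite. Let $M_i:\Gamma_0\to\mathbb M$ be finitely many continuous homomorphisms. Let $W'\ge0$ be positive definite, and assume that $W=W'\prod_ie^{-\lambda|M_i|^2}$ has finite positive integral. Then $W=\sum_SW_S$, where
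\[
W_S=W'\prod_{i\in S}\rho^1(M_i)\prod_{i\notin S}\rho^0(M_i).
\]
If $S$ is chosen with probability $\int W_S/\int W$, then $\PP(S\supset S_0)\le(4z)^{\#S_0}$ for every $S_0$.
\end{lem}

\begin{proof}
We have $\rho^1(0)=z$. The Fourier transform of $\rho^1$ is therefore
\[
z+\sum_{M\ne0}e^{-\lambda|M|^2}\cos(t\cdot M)\in[0,2z].
\]
So both $\rho^1$ and $\frac{2z}{1-z}\rho^0-\rho^1$ are positive definite. For $i\in S$ it follows that $\frac{2z}{1-z}W_{S\setminus\{i\}}-W_S$ is positive definite, and \eqref{pd} gives $\int W_S\le4z\int W_{S\setminus\{i\}}$. Hence $\int W_S\le(4z)^{\#S_0}\int W_{S\setminus S_0}$ whenever $S\supset S_0$. Now sum over $S$.
\end{proof}

\subsection{Compatibility}

Since $T_1T_2T_3=1$,
\begin{equation}\label{second}
\partial_1^2=-T_1\partial_3\partial_1-T_2^{-1}\partial_1\partial_2,\qquad
\partial_2^2=-T_2\partial_2\partial_3-T_1^{-1}\partial_1\partial_2 .
\end{equation}
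The components of $\inc^*\chi$ are translates of $\partial_2\partial_3\chi$, $\partial_3\partial_1\chi$ and $\partial_1\partial_2\chi$. So $\inc^*$ annihilates affine functions, and by \eqref{second} the field $\inc^*\chi$ controls all second differences of $\chi$ locally. Also $D^*\inc^*=0$. In mechanical terms, $\chi$ is an Airy stress function.

\begin{lem}\label{l:alg}
Let $B=B(x,r)$.
\begin{itemize}
\item[\rm(i)] If $n$ is a bond field supported in $B$ and $\inc n=0$, then $n=Dv$ with $v$ supported in $B$. If $n$ is integer-valued, then $v$ takes values in $\cL^*$.
\item[\rm(ii)] If $D^*s=0$ on $B$, then $s=\inc^*\chi$ on the bonds in $B$, for some function $\chi$.
\item[\rm(iii)] If $q:\cL\to\Z$ is supported in $B$ and orthogonal to all affine functions, then $q=\inc n$ for an integer field $n$ supported in $B(x,r+2)$.
\end{itemize}
\end{lem}

\begin{proof}
We identify finitely supported functions with Laurent polynomials in $T_1,T_2$.

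(i) In this ring, $\partial_1,\partial_2,\partial_3$ are pairwise non-associate primes. So $\inc n=0$ gives $n_j=\partial_jv_j$ with finitely supported $v_j$, and then $v_1+v_2+v_3=0$. Define $v$ by $v\cdot e_j=v_j$. The formulas
\[
v_j(y)=-\sum_{m\ge0}n_j(y+me_j)=\sum_{m<0}n_j(y+me_j)
\]
give the integrality and, as $B$ is convex, the claim on the support.

(ii) By (i), $s$ is orthogonal to every field supported in $B$ that lies in the kernel of $\inc$. The claim follows by finite-dimensional duality.

(iii) Write $q=P(T_1,T_2)\mathbf 1_{\{y\}}$, where $y$ is a corner of $B$ and $P$ is an integer polynomial of degree at most $2r$ in each variable. By assumption, $P$ and its gradient vanish at $(1,1)$. Expanding at this point gives $q=\partial_1^2\alpha_1+\partial_1\partial_2\alpha_2+\partial_2^2\alpha_3$, with integer-valued $\alpha_i$ supported in $B$. Now use \eqref{second}.
\end{proof}

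\subsection{Diverting a stress around the islands}

\begin{lem}\label{l:divert}
There is an absolute constant $C_1$ with the following property. Consider a history of length $k$ and a bond field $s\in\ell^2$ with $D^*s=0$ on $\bigcup_{j<k}U_j$. Then there is a finitely supported $\chi$ such that $s'=s-\inc^*\chi$ vanishes in $B_I$ for every island $I$ of level less than $k$, and
\[
\|s'-s\|\le\sum_{j<k}C_1^{j+1}\|s\|_{U_j}.
\]
Both $\chi$ and $s'$ are supported within distance $L_k$ of $\supp s$.
\end{lem}

\begin{proof}
Let $X$ be the space of all $t\in\ell^2$ with $D^*t=0$ on $\bigcup_{j<k}U_j$. Let $t\in X$, let $I$ have level $j<k$, and put $R=R_j$. By Lemma \ref{l:alg}(ii), $t=\inc^*\chi_I$ in $B(x_I,5R)$. We subtract an affine function so that $\chi_I$, $\partial_1\chi_I$ and $\partial_2\chi_I$ have mean zero on $B(x_I,4R)$. By \eqref{second} and the discrete Poincar\'e inequality, applied twice,
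\[
R^{-2}\|\chi_I\|+R^{-1}\|\nabla\chi_I\|+\|\nabla^2\chi_I\|\le C\|t\|_{B(x_I,5R)},
\]
where the norms on the left are taken over $B(x_I,4R)$. In particular, on this rhombus $\chi_I$ is determined by $t$ and depends linearly on it.

Let $\varphi_I$ be a cut-off function that equals $1$ on $B(x_I,2R+2)$ and vanishes outside $B(x_I,3R)$, with first and second differences bounded by $C/R$ and $C/R^2$. Define
\[
\Pi_jt=\sum_{I\text{ of level }j}\inc^*(\varphi_I\chi_I).
\]
Then $\Pi_j:X\to X$ is linear and $\|\Pi_jt\|\le(C_1-1)\|t\|_{U_j}$ for an absolute $C_1$. The field $(1-\Pi_j)t$ vanishes in every $B(x_I,2R_j)$ of level $j$. If $t$ vanishes in $B(x_I,5R_j)$, then $\varphi_I\chi_I=0$. Hence $\Pi_jt$ and its Airy function are supported within distance $10R_j$ of $\supp t$.

We treat the largest islands first and set
\[
s'=(1-\Pi_0)(1-\Pi_1)\cdots(1-\Pi_{k-1})s .
\]
The factors with index $i<j$ enlarge the support by at most $\sum_{i<j}10R_i\le L_j\ll R_j$. This proves that $s'$ vanishes in each $B_I$, and also the claim on the supports. The norm bound follows from $\|1-\Pi_i\|\le C_1$ and the identity
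\[
s-s'=\sum_{j<k}(1-\Pi_0)\cdots(1-\Pi_{j-1})\Pi_js .\qedhere
\]
\end{proof}

\subsection{The energy of a charged island}

\begin{lem}\label{l:energy}
Inequality \eqref{energy} holds for every history $\h$ of length $k$ and every island $I$ of level $k$.
\end{lem}

\begin{proof}
Place $x_I$ at the origin, and fix a unit vector $a=(a_0,a')\in\R\times\R^2$. Set
\[
r=\Lambda_k^\sigma L_k,\qquad T=\log\frac{R_k}{2r}=(1-2\sigma-o(1))\log\Lambda_k .
\]
Lemma \ref{l:test} gives a function $\chi_0$ that equals $a_0+a'\cdot x$ for $|x|\le r$ and vanishes for $|x|\ge R_k/2$. Its stress $s=\inc^*\chi_0$ is supported in $\{r/2\le d(x,0)\le2R_k/3\}$ and satisfies
\[
|s(x)|\le\frac C{T|x|},\qquad \|s\|^2\le(1+\sigma+o(1))\frac{\bKT}{4T}.
\]

Let $j<k$. The centers of the islands of level $j$ are more than $L_{j+1}$ apart, and $L_{j+1}\le L_k\ll r$. So near $\supp s$ the majorant $C/(T|x|)$ varies by a bounded factor over distances $L_{j+1}$. We compare its square sum over each $B(x_{I'},5R_j)$ with that over the disjoint rhombi $B(x_{I'},L_{j+1}/2)$, and obtain
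\[
\|s\|_{U_j}^2\le C\Big(\frac{R_j}{L_{j+1}}\Big)^2\frac1T=\frac{C\Lambda_j^{-2\sigma}}T .
\]
Since $D^*s=0$, Lemma \ref{l:divert} applies. Together with \eqref{sum} it gives $s'=\inc^*(\chi_0-\chi)$ with
\begin{equation}\label{sprime}
\|s'\|^2\le(1+\sigma+o(1))\frac{\bKT}{4T}.
\end{equation}

Both $\chi$ and $s'$ are supported in $\{r/3\le d(x,0)\le R_k\}$, a set that does not meet $A_k$. Moreover, $s'$ vanishes in every $B_{I'}$ of lower level, and these rhombi contain all bonds that touch $A_0\setminus A_k$. Thus $s'$ is supported in $F_I$.

The function $\chi_0-\chi$ equals $a_0+a'\cdot x$ on $I$ and vanishes on $A_k\setminus I$. By \eqref{second}, it is affine on every deleted island. For $\e\in V_\h$ we conclude that
\[
(s',\e)=(\chi_0-\chi,\inc\e)=a\cdot M_I(\e).
\]
Take $a$ parallel to $M_I(\e)$. The Cauchy--Schwarz inequality and \eqref{sprime} give
\[
\frac{\beta_1}2\|\e\|_{F_I}^2\ge\frac{2\beta_1}{\bKT}\,\frac{1-2\sigma-o(1)}{1+\sigma}\,\log\Lambda_k\,|M_I(\e)|^2 .
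\]
By \eqref{sigma}, the right-hand side is at least $\lambda_k|M_I(\e)|^2$.
\end{proof}

\subsection{Sparseness}

The last step is a counting argument of a kind familiar from the theory of error correction; compare \cite{Ga86,BH13}.

\begin{lem}\label{l:sparse}
Consider a random history. Assume that, conditionally on $A_0,\dots,A_k$, any $m$ given islands of level $k$ all survive with probability at most $(C\Lambda_k^{-2-2\sigma})^m$. Set $p_k=L_k^{-\sigma}=\Lambda_k^{-10}$. Assume for $k=0$ that
\begin{equation}\label{sparse}
\PP\big(A_k\cap B(x,L_k)\ne\emptyset\text{ for all }x\in X\big)\le p_k^{\#X}
\end{equation}
for every finite set $X$ with mutual distances greater than $10L_k$. Then this holds for all $k$, and \eqref{Uk} follows.
\end{lem}

\begin{proof}
Suppose that \eqref{sparse} holds for $k$. Fix a grid such that the rhombi of radius $L_k$ around its points cover $\cL$, and each rhombus of radius $4L_{k+1}$ contains at most $C\Lambda_k^2$ grid points.

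Let $X$ have mutual distances greater than $10L_{k+1}$. Suppose that for each $x\in X$ there is $y\in A_{k+1}\cap B(x,L_{k+1})$. For each $x$ there are two cases.
\begin{enumerate}
\item Some $y'\in A_k$ satisfies $12L_k<d(y,y')\le2L_{k+1}$. We record two grid points, within distance $L_k$ of $y$ and of $y'$. They are more than $10L_k$ apart.
\item There is no such $y'$. Then $A_k\cap B(y,12L_k)$ is an island of level $k$, and it has survived. We record one grid point within distance $L_k$ of $y$. Together with $A_k$, this point determines the island.
\end{enumerate}
The points recorded for $x$ lie in $B(x,4L_{k+1})$. So \eqref{sparse} applies to the set of all recorded points, and the islands from the second case are distinct. Summing over all possible records, we bound the probability at level $k+1$ by
\[
\big(C\Lambda_k^4\,p_k^2+C\Lambda_k^2\,p_k\,\Lambda_k^{-2-2\sigma}\big)^{\#X}.
\]
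The bracket equals $Cp_k(\Lambda_k^{-6}+\Lambda_k^{-2\sigma})$, which is at most $p_k\Lambda_k^{-\sigma}=p_{k+1}$.

Finally, $x\in U_k$ implies that $A_k$ meets $B(x,L_{k+1})$. This has probability at most $C\Lambda_k^2p_k$.
\end{proof}

\section{Physical consequences of Theorem \ref{t:main}}\label{s:phys}

\subsection{Proof of Theorem \ref{t:phases}}\label{s:melt}

The upper bounds in (H) and (L) combine a percolation representation with rigid motions of the percolation clusters, in the spirit of \cite{ISV02}.

\begin{proof}[Proof of Theorem \ref{t:phases}]
\textit{Step 1: the solid.} The lower bounds follow from \eqref{main} and Lemma \ref{l:V}. Here we use that $\cV^{1/2}$ is a norm, so that $\cV(f)$ is uniformly bounded for the characters $\psi(x)$ and $\psi(x)\overline{\psi(y)}$.

For the upper bound, let $v$ be finitely supported and let $N$ be large. The flow $u\mapsto u+tv$, $\theta\mapsto\theta+t\omega(v)$ leaves $q$ and $\tau$ unchanged. By \eqref{sw},
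\[
|\langle\xi_f\rangle_N|\le\exp\Big(-\frac{2\pi^2}\beta\,\frac{(f,v)^2}{\|Dv\|^2+\kappa\|\nabla\omega(v)\|^2}\Big).
\]
Let $N\to\infty$, optimize over $v$, and use Lemma \ref{l:V}.

\smallskip
\textit{Step 2: percolation.} Let $J=\beta(1+96w)\le J_*$. By \eqref{incnorm} and Lemma \ref{l:mono}, it suffices to prove the upper bounds in (H) and (L) with $\beta H$ replaced by
\[
\frac J2\big(\|\e\|^2+\|\tau\|^2\big)+\frac{\beta\kappa}2\|\nu\|^2 .
\]
Note that all the correlations are nonnegative, by \eqref{pd}. Summing over the integers in $\e$ and $\tau$ turns the weight into $e^{-\beta\kappa\|\nu\|^2/2}\prod_zW_z(u,\theta)$. Here $W_z$ is the product of the at most four factors \eqref{villain} that come from $\e_j(z)$ and $\tau(z)$.

Let $p$ be a small absolute constant, and choose $J_*$ so that $|W_z-1|\le p$. We write $W_z=(1-p)+(W_z-1+p)$, expand the product, and call $z$ \emph{open} if the second term is chosen. Given $(u,\theta,\nu)$, the sites are open independently, each with probability at most $4p$. So the open set is stochastically dominated by an independent one of density $4p$.

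Join each open site $z$ to $z+e_1$, $z+e_2$ and $z+e_3$. This partitions $\cL$ into clusters. Let $\ell(z)$ be the $d$-diameter of the cluster of $z$. For small $p$, counting paths gives
\begin{equation}\label{subcrit}
\PP(\ell(z)\ge m)\le Ce^{-m}.
\end{equation}
The factor of an open site is unchanged if we translate or rotate its cluster rigidly.

Condition on the open set. If the cluster of $x$ lies in $\Omega$ and does not contain $y$, then translating it shows that $e^{2\pi iG\cdot(u(x)-u(y))}$ has conditional expectation zero. By \eqref{subcrit}, $g_G$ decays exponentially.

\smallskip
\textit{Step 3: the liquid.} If also $\beta\kappa\le J_*$, we sum over the integers in $\nu$ too, and include the three bending factors at $z$ in $W_z$. Step 2 still applies after decreasing $J_*$. We may now rotate the clusters of $x$ and $x+e_1$ together by \eqref{rot}. Thus $\psi(x)\overline{\psi(y)}$ has conditional expectation zero unless these clusters meet $\{y,y+e_1\}$ or leave $\Omega$. This proves (L).

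\smallskip
\textit{Step 4: upper bound in the hexatic.} We return to the open set of Step 2. Let $r=d(x,y)$ be large, and put $m=r^{1/8}$. Let $a_0(z)$ equal $1$ for $d(z,x)\le\sqrt r$, vanish for $d(z,x)\ge r/4$, and be affine in $\log d(z,x)$ in between. Let $a(z)$ be the maximum of $a_0$ over the cluster of $z$.

Outside an event of probability $Cr^2e^{-m}$, we have $\ell<m$ on $B(x,r)$. Then $a=1$ near $x$, $a=0$ outside $B(x,r/2)$, and
\[
\|\nabla a\|^2\le\frac{C\,\Xi}{(\log r)^2},\qquad
\Xi:=\sum_{\sqrt r/2\le d(z,x)\le r}\frac{(1+\min\{\ell(z),m\})^2}{d(z,x)^2}.
\]
The variable $\Xi$ is increasing in the open set, so we may estimate it for independent sites. By \eqref{subcrit}, $\EE\,\Xi\le C\log r$. Each summand depends only on the sites within distance $m+2$ of $z$. Hence
\[
\operatorname{Var}\Xi\le Cm^2\sum_{d(z,x)\ge\sqrt r/2}d(z,x)^{-4}\le Cr^{-3/4}.
\]
So $\|\nabla a\|^2\le C/\log r$ outside an event of probability $Cr^{-3/4}$.

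As $a$ is constant on clusters, the flow
\[
u(z)\mapsto u(z)+ta(z)\phi z^\perp,\qquad\theta\mapsto\theta+ta,\qquad\nu\mapsto\nu+t\nabla a
\]
preserves the factors of all open sites. It multiplies both $\psi(x)\overline{\psi(y)}$ and $\psi(x)$ by $e^{2\pi it}$. We apply \eqref{sw} conditionally on the open set, with $\alpha=\beta\kappa\|\nabla a\|^2$, and find
\[
g_6(x,y)+\langle\psi(x)\rangle\le2r^{-c/(\beta\kappa)}+Cr^{-3/4}.
\]
Letting $r\to\infty$ also gives $\langle\psi(x)\rangle=0$.

\smallskip
\textit{Step 5: lower bound in the hexatic.} Delete from \eqref{H} all terms except those with $\tau(x)$, $\tau(y)$, $\nu_1$ and $\nu_2$. This can only lower $g_6(x,y)$. Under Haar measure, $\omega(u)(x)$ and $\omega(u)(y)$ are independent and uniform. By \eqref{villain}, integrating out $u$ leaves $e^{-4\pi^2/\beta}$ times the Villain correlation with $K=\beta\kappa$. Now \eqref{FS} completes the proof.
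\end{proof}

\subsection{Two transitions}

By Lemma \ref{l:mono}, all correlations are nondecreasing in $\beta$. We can therefore define two transition points by
\[
\beta_{\rm iso}=\sup\{\beta: g_6\text{ decays exponentially}\},\qquad
\beta_{\rm melt}=\inf\{\beta:\langle\psi(0)\rangle>0\}.
\]
For $\beta>\beta_{\rm melt}$ the continuous symmetry \eqref{rot} is spontaneously broken. Theorems \ref{t:main} and \ref{t:phases} give
\[
0<\beta_{\rm iso}<\beta_{\rm melt}<\infty\quad\text{if }\kappa>(1+96w)\frac{K_*}{J_*},
\qquad
\limsup_{w\to\infty}\ \sup_{\kappa\ge0}\ \beta_{\rm melt}Yb^2\le16\pi .
\]

The proof of Theorem \ref{t:main} also describes the defects in the solid. Let $\kappa=0$, $\beta\ge\beta_1$ and $\beta w\ge\gamma_0$. Then the deleted islands partition the disclinations into clusters, each with zero Frank angle and zero Burgers vector. By \eqref{sparse}, a given site belongs to a cluster of diameter greater than $r$ with probability at most $Cr^{-\sigma}$, uniformly in $N$.

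\subsection{Other bond energies}

The solid phase does not depend on the bonds being exactly harmonic. It persists for the sinusoidal bond potential, which has no slip variables at all.

\begin{prop}\label{p:cos}
Give $u\in(\R^2/\cL^*)^\Omega$ the weight $\prod_{e\in\cE}\exp\big(\beta\cos2\pi(Du)_e\big)$. For each $\delta\in(0,1)$ and all large $\beta$,
\[
\langle\xi_f\rangle_N\ge(1-\delta)e^{-\delta\cV(f)}
\]
for all $N$ and all $f$ as in Theorem \ref{t:main}. In particular, this model has long-range orientational order.
\end{prop}

\begin{proof}
By the theorem of Hartman and Watson \cite{HW74}, $e^{\beta\cos2\pi t}$ is proportional to $\int\vartheta_J(t)\,\mu_\beta(dJ)$ for a probability measure $\mu_\beta$ on $(0,\infty)$. Comparing first Fourier coefficients gives $\int e^{-2\pi^2/J}d\mu_\beta\to1$ as $\beta\to\infty$. Hence $\mu_\beta((0,J_0))\to0$ for each fixed $J_0$.

The Gibbs measure is thus a mixture of the measures on $\Gamma_0$ with weights $\exp(-\frac12\sum J_e\e_e^2)$. The law of $(J_e)$ has density proportional to $\int\prod\vartheta_{J_e}((Du)_e)\,du$ with respect to $\mu_\beta^{\otimes\cE}$. By \eqref{villain}, this density is nondecreasing in each $J_e$.

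Take $\beta_1=4\pi^2/\delta>\bKT$, fix $L_0$ as in Section \ref{s:pf}, and let $\gamma$ be large. Put $J_0=\beta_1+96\gamma$, and call a bond \emph{weak} if $J_e<J_0$. By the Harris inequality, any $m$ given bonds are all weak with probability at most $\mu_\beta((0,J_0))^m$.

Condition on $(J_e)$. Let $F$ be the set of bonds that are not weak, and let $A'$ be the set of sites $x$ for which $q(x)$ involves a weak bond. By \eqref{incnorm}, the weight equals
\[
e^{-Q(\e)}\,e^{-\beta_1\|\e\|_F^2/2}\prod_{x\notin A'}e^{-\gamma q(x)^2}
\]
for a quadratic form $Q\ge0$. We split the last factors by Lemma \ref{l:split}, add $A'$ to $A_0$, and include $e^{-Q}$ in $P_\h$.

The endpoints of weak bonds now lie in $A_0$, so the sets $F_I$ and $O$ contain no weak bond. For large $\gamma$ and then large $\beta$, hypothesis \eqref{sparse} holds for $k=0$ under the joint law of $(J_e)$ and $A_0$. The rest of the proof in Section \ref{s:pf} is unchanged, and gives \eqref{main} with $\beta_1$ in place of $\beta$.
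\end{proof}

\begin{rem}[The Ariza--Ortiz model]
In \cite{AO05,GT22} the slip of a bond is a lattice vector. In the plane, with a quadratic core energy, the state is a field $\zeta_j\equiv\partial_ju$ modulo $\cL$ on $\cE$, and the energy is
\[
\frac12\sum_j\|\zeta_j\cdot e_j\|^2+w'\|\operatorname{curl}\zeta\|^2,\qquad w'>0 .
\]
Here $\operatorname{curl}\zeta$ is the circulation around each triangle. This form is strictly positive. So for small $t>0$, depending on $N$, it dominates $\frac14\sum_j\|\zeta_j\cdot e_j\|^2+t\sum_j\|\zeta_j\cdot e_j^\perp\|^2$. Since $\cL\cdot e_j=\frac12\Z$, the limit $t\to0$ is our model for the displacement $2u$, with $w=\kappa=0$ and inverse temperature $\beta/8$. By Lemma \ref{l:mono}, the lower bounds in {\rm(S)} hold at low temperature for the correlations of $2u$, with $\beta/8$ in place of $\beta$. This is a planar counterpart of the theorem of \cite{GT22}.
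\end{rem}

\section{Future perspectives}\label{s:future}

We have shown that a planar lattice with unrestricted disclinations has the three phases of KTHNY theory. Several questions remain open. First, we bound $\beta_{\rm melt}$ by the value $16\pi/(Yb^2)$ from one side only. The other side requires a proof that dilute dislocations screen each other whenever $\beta<\bKT$. Second, our results say nothing about the order of the transitions, nor about whether a hexatic phase exists for small $\kappa$. Third, our energy is invariant only under linearized rotations. The energy of \cite{CvM} is fully frame indifferent, and for such energies the positive definiteness behind Lemma \ref{l:split} is not available. A substitute for that lemma would be a natural first step towards orientational order in systems of particles.

\appendix
\section{Appendix}

\begin{lem}\label{l:V}
For $\kappa\ge0$, let $\cV_\kappa(f)$ be defined by \eqref{V} with denominator $\|Dv\|^2+\kappa\|\nabla\omega(v)\|^2$. It is finite if $\sum f=0$. For $f=G(\mathbf 1_{\{x\}}-\mathbf 1_{\{y\}})$ and $x\ne y$,
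\[
\cV_\kappa(f)=\frac{8|G|^2}{3\sqrt3\,\pi}\log|x-y|+O(1),
\]
where the error is bounded in terms of $G$ and $\kappa$.
\end{lem}

\begin{proof}
The symbol of $D^*D$ is $\sum_j|e^{ik\cdot e_j}-1|^2e_j\otimes e_j$. It is invertible for $k\notin2\pi\cL^*$, since then at least two of the three coefficients are nonzero. The bending term adds a nonnegative matrix of order $|k|^4$. The total symbol $S(k)$ therefore satisfies, near $k=0$,
\[
S(k)=\frac38\big(|k|^2\mathrm{Id}+2k\otimes k\big)+O(|k|^4),\qquad
S(k)^{-1}=\frac8{3|k|^2}\Big(\mathrm{Id}-\frac23\frac{k\otimes k}{|k|^2}\Big)+O(1).
\]
By Parseval's identity, $\cV_\kappa(f)$ is the mean of $\overline{\hat f}\cdot S^{-1}\hat f$ over the Brillouin zone, which has area $8\pi^2/\sqrt3$. This mean is finite if $\hat f(0)=0$.

For the given $f$, the integrand is $2(1-\cos k\cdot(x-y))\,G\cdot S^{-1}G$. The disc $|k|\le|x-y|^{-1}$ contributes $O(1)$. Outside this disc the cosine contributes $O(1)$, by one integration by parts in the leading term. The angular mean of the leading term of $G\cdot S^{-1}G$ is $16|G|^2/(9|k|^2)$. So the coefficient of $\log|x-y|$ is $\frac{\sqrt3}{8\pi^2}\cdot2\cdot2\pi\cdot\frac{16}9|G|^2$, as claimed.
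\end{proof}

\begin{lem}\label{l:test}
Let $\sigma>0$, and let $(a_0,a')\in\R\times\R^2$ be a unit vector. For large $r$ and $T$ there is a function $\chi_0$ that equals $a_0+a'\cdot x$ for $|x|\le r$, vanishes for $|x|\ge re^T$, and satisfies
\[
|\inc^*\chi_0(x)|\le\frac C{T|x|},\qquad
\|\inc^*\chi_0\|^2\le(1+\sigma+o(1))\frac{\bKT}{4T}.
\]
Here $C$ depends only on $\sigma$, and $o(1)\to0$ as $r,T\to\infty$, uniformly in $(a_0,a')$.
\end{lem}

\begin{proof}
Fix a smooth function $h$ with $h=1$ on $(-\infty,0]$, $h=0$ on $[1,\infty)$ and $\int (h')^2\le1+\sigma$. Set
\[
\chi_0(x)=(a_0+a'\cdot x)\,h\Big(\frac{\log(|x|/r)}T\Big).
\]
Then $|\nabla^2\chi_0|\le C/(T|x|)$ and $|\nabla^3\chi_0|\le C/(T|x|^2)$ for the derivatives on $\R^2$, and both vanish outside the annulus. The first bound gives the pointwise claim.

Every symmetric $2\times2$ matrix $A$ satisfies
\[
\sum_{i<j}(e_i\cdot Ae_j)^2=\frac9{16}(\operatorname{tr}A)^2-\frac32\det A .
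\]
Moreover, $\int\det\nabla^2\chi_0=0$, and $\cL$ has density $2/\sqrt3$. Replacing differences by derivatives and sums by integrals, we obtain
\[
\|\inc^*\chi_0\|^2=\frac{3\sqrt3}8\int_{\R^2}(\Delta\chi_0)^2\,dx+O\Big(\frac1{rT^2}\Big).
\]
Finally,
\[
\Delta\chi_0=\frac{2\,a'\cdot x}{T|x|^2}\,h'+\frac{a_0+a'\cdot x}{T^2|x|^2}\,h'' ,
\qquad\text{so}\qquad
\int(\Delta\chi_0)^2\,dx=\frac{4\pi|a'|^2}T\int(h')^2+O(T^{-2}).
\]
The claim follows from $\frac{3\sqrt3}8\cdot4\pi=\bKT/4$.
\end{proof}

\end{document}
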